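\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Op}{Op}
\newcommand{\ve}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
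\newcommand{\bc}{\mathbf c}

\begin{document}

\title{Large values of the sup-norm of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the fourteenth moment, over the spectral parameter, of the sup-norm of the Eisenstein series on the modular surface. On compact sets this gives the exponent $2/7$ for almost all spectral parameters. In the bounds of Huang and Xu, which are uniform in the point and in the square-free level, we replace the exponent $3/8$ by $9/28$ for all spectral parameters and by $4/13$ for almost all. The proofs apply decoupling to deformations of a theta integral.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How large can a Laplace eigenfunction on the modular surface be? For an $L^2$-normalized Hecke--Maass cusp form with spectral parameter $t_j$, Iwaniec and Sarnak \cite{IS} proved the bound $t_j^{5/12+\ve}$. This paper concerns the continuous spectrum. Let $E(z,s)$ be the Eisenstein series for $SL_2(\bbZ)$, write $y=\Im z$, and remove the constant term by setting
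\[
F(z,s)=E(z,s)-y^s-\varphi(s)y^{1-s}.
\]
Young \cite{Y} obtained $E(z,1/2+iT)\ll T^{3/8+\ve}$ on compact sets by amplification. Huang and Xu \cite{HX} proved that
\begin{equation}\label{shape}
E(z,1/2+iT)=y^{1/2+iT}+\varphi(1/2+iT)y^{1/2-iT}+O(y^{-1/2}+T^{\theta+\ve})
\end{equation}
for all $z\in\bbH$ with $\theta=3/8$, and Assing \cite{A} carried the method over to number fields. Building on Titchmarsh \cite{T}, Blomer \cite{B} reached the Weyl exponent $1/3$ on compact sets. Nordentoft \cite{N} extended this to
\begin{equation}\label{Nord}
E(z,1/2+iT)\ll y^{1/2}T^{1/3+\ve}
\end{equation}
on the standard fundamental domain $\cD$. Because of the factor $y^{1/2}$, this does not improve $\theta$, and we know of no published value below $3/8$.

Put
\[
\cF(t)=\sup_{z\in\cD}|F(z,1/2+it)|,\qquad \cM(t)=\sup_{z\in\cD}y^{-1/2}|E(z,1/2+it)|.
\]
We say that a bound holds for \emph{almost all} $T$ if, for each small $\ve>0$, the exceptional $T\le X$ have measure $O(X^{1-\ve})$. The exceptional set is not allowed to depend on $z$.

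\begin{theorem}\label{thm1}
For $T\ge1$ we have
\[
\cF(T)\ll T^{9/28+\ve},\qquad \int_1^T\cF(t)^{26}\,dt\ll T^{9+\ve}.
\]
Consequently \eqref{shape} holds throughout $\bbH$ with $\theta=9/28$ for every $T\ge1$, and with $\theta=4/13$ for almost all $T$.
\end{theorem}

Our sharpest result uses the normalization of \eqref{Nord}.

\begin{theorem}\label{thm2}
For $T\ge1$ we have
\[
\int_1^T\cM(t)^{14}\,dt\ll T^{5+\ve}.
\]
In particular, for almost all $T$ we have $E(z,1/2+iT)\ll y^{1/2}T^{2/7+\ve}$ simultaneously for all $z\in\cD$.
\end{theorem}

\begin{remark}\label{rem1}
The proof also shows that $\cM(T)\ll T^{5/16+\ve}$ for every $T\ge1$. The difficulty in the moment bounds is that $z$ may depend arbitrarily on $t$. For mean values at a fixed point see Kelmer, Kontorovich and Lutsko \cite{KKL}.
\end{remark}

Next let $E_\fa(z,s)$ be the Eisenstein series at a cusp $\fa$ of $\Gamma_0(q)$, with constant term $\delta_\fa y^s+\varphi_\fa(s)y^{1-s}$.

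\begin{theorem}\label{thm3}
For all square-free $q$, all $\fa$ and all $z\in\bbH$,
\[
E_\fa(z,1/2+iT)=\delta_\fa y^{1/2+iT}+\varphi_\fa(1/2+iT)y^{1/2-iT}+O\big(q^{-1/2+\ve}(y^{-1/2}+T^{\theta+\ve})\big).
\]
Here $\theta=9/28$ for every $T\ge1$, and $\theta=4/13$ for almost all $T$, with an exceptional set independent of $q$. If $\fa\sim\infty$ and $y\gg1/q$, the term $y^{-1/2}$ can be omitted.
\end{theorem}

\begin{remark}
These exponents are not expected to be optimal. The first Fourier coefficient shows that $\theta\ge1/6$. On compact sets the conjectured bound is $T^\ve$, which at $z=i$ contains the Lindel\"of hypothesis for $\zeta_{\mathbb Q(i)}$. We cannot reach either value, even for almost all $T$.
\end{remark}

We use no amplifier. The Eisenstein series is a superposition of about $T^{2/3}$ theta sums, and the triangle inequality gives the exponent $1/3$. To find cancellation between the theta sums we deform the whole superposition. Small deformations only rotate the theta sums by polynomial phases, so decoupling applies at every scale and bounds a high moment over the family.

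Several ideas are borrowed. The analysis of short Gauss sums through their high moments goes back to Bombieri and Iwaniec \cite{BI}, and Bourgain \cite{Bo} combined it with decoupling. Theorem \ref{thm2} is modelled on Heath-Brown's twelfth moment \cite{HB}. We regard theta sums as functions on a homogeneous space, as in the work of Marklof and Welsh \cite{MW}. Decoupling in small steps is an idea of Pramanik and Seeger \cite{PS}, and our treatment of the cusp is in the spirit of Eskin, Margulis and Mozes \cite{EMM}.

Throughout, $\ve>0$ is small, $T$ is large in terms of $\ve$, $a=T^{-1/3}$, and $\lambda\asymp T^\ve$ is a power of $2$. Implied constants may depend on $\ve$, and $A\lesssim B$ means $A\ll\lambda^CB$ with $C$ absolute. Section \ref{s2} sets up the theta integral and its deformations. Section \ref{s3} proves the decoupling inequality, and Section \ref{s4} contains the lattice point counts. They are combined in Section \ref{s5}, and the last three sections deduce the theorems.

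\section{Preliminaries}\label{s2}

\subsection{Reduction to smooth sums}

Let $\Lambda_z=y^{-1/2}(\bbZ z+\bbZ)$. For $y\gg1$ it has $O(R^2+R\sqrt y)$ nonzero points of modulus at most $R$. For $\tau\asymp T$ and $\alpha\in\bbC$ put
\[
S(z,\alpha,\tau;M)=\sum_{x\in\Lambda_z}W(\log|x/M|)\,|x|^{-1}e\big(\tau\log|x/M|+\Re(\alpha x)\big).
\]
Here $W$ is supported in $[-1,1]$ and satisfies $W^{(j)}\ll_j1$. It may vary with all the parameters.

We have $2\zeta(2s)E(z,s)=\sum_{0\ne x\in\Lambda_z}|x|^{-2s}$. The product of this function with $\pi^{-s}\Gamma(s)$ is invariant under $s\mapsto1-s$, and its residues at $0$ and $1$ do not depend on $z$. We apply the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK}, use $1/\zeta(1+2it)\ll\log t$, and bound the terms with $|x|\ll T^{2/7}$ trivially. For $t\in[T,2T]$ and $z\in\cD$ with $y\le T^{1/2}$ this gives
\begin{equation}\label{afe}
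|E(z,1/2+it)|+|F(z,1/2+it)|\lesssim T^{2/7}+\max_{T^{2/7}\le M\le\lambda T^{1/2}}|S(z,0,t/\pi;M)|,
\end{equation}
where $M$ runs over powers of $2$. For $y>T^{1/2}$, \cite[Lemma 2.3]{HX} gives
\begin{equation}\label{high}
F(z,1/2+it)\ll(t/y)^{1/2}\log^2t+t^{1/6+\ve}\ll T^{2/7}.
\end{equation}

\begin{lemma}\label{short}
If $y\asymp1$ and $T^{2/7}\le M\le T^{1/3}$, then $S(z,\alpha,\tau;M)\ll T^{2/7}$.
\end{lemma}

\begin{proof}
Let $N=MT^{-2/7}$. Apply the Weyl--van der Corput inequality twice, with shifts $h_1,h_2\in\Lambda_z$ of modulus at most $N$ and $N^2$. If $h_1h_2\ne0$, the new phase is $\Re\Psi$ with $\Psi$ holomorphic and $|\Psi^{(j)}|\asymp RM^{-j}$, where $R=T|h_1h_2|/M^2\gg M$. Its Hessian determinant is $-|\Psi''|^2$. After Poisson summation $O(R^2/M^2)$ frequencies matter, and each contributes $O(M^2/R)$ by stationary phase. So the differenced sum is $O(R)$, and
\[
(|S|/M)^4\ll N^{-4}+TN^3M^{-4}\ll N^{-4}.\qedhere
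\]
\end{proof}

\subsection{The theta integral}

We identify $\bbR^2$ with $\bbC$ and pair a position $x$ with a frequency $\xi$ by $\Re(x\xi)$. The gradient of $\tau\log|x|$ is then $\tau/x$. Let $\Op(H)$ be the Weyl quantization of $H(x,\xi)$. The operators $e(\Op(H))$, with $H$ a real polynomial of degree at most $2$, generate a group of unitary operators on $L^2(\bbC)$. Modulo scalars it is $G=Sp_4(\bbR)\ltimes\bbR^4$, and the Wigner function satisfies $\mathcal W_{g\psi}=\mathcal W_\psi\circ g^{-1}$; see \cite{F}.

Put $\Theta(\psi)=\sum_{x\in\bbZ^2}\psi(x)$. Up to unimodular constants, $\Theta$ is invariant under a subgroup $\Gamma$ of finite index in $Sp_4(\bbZ)\ltimes\bbZ^4$; see \cite{MW}. These constants will disappear when we take absolute values. Poisson summation in the difference of the two variables gives
\begin{equation}\label{wigner}
|\Theta(\psi)|^2=\frac14\sum_{(x,\xi)\in\frac12\bbZ^4}e(2\Re(x\xi))\,\mathcal W_\psi(x,\xi).
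\end{equation}

Fix $M$, and fix an even smooth function $b$ supported in the unit disc with $\int b=1$. For $s\in\bbC/2\pi i\bbZ$ define
\[
\psi_{s,\tau}(x)=\frac{e(\tau\log|x/M|)}{a|x|}\,b\Big(\frac{\log(x/M)-s}{a}\Big).
\]
The coordinates \emph{centred at $s$} are $U=x/(Me^s)$ and $V=Me^s\xi/\tau$. The map
\[
N_{s,\tau}(x,\xi)=(h,k)=\big((U-1)/a,\ a\tau(U+V-2)\big)
\]
is affine and symplectic. The corresponding operator rescales $\psi_{s,\tau}$ and removes the quadratic Taylor polynomial of its phase. Since $a^3\tau\asymp1$, the result lies in a bounded subset of $C_c^\infty(\bbC)$.

For $\fz=(g,\tau)$ and a large constant $A_0=A_0(\ve)$ put
\[
\vartheta(\fz,s)=\Theta(g\psi_{s,\tau}),\qquad
\fm(\fz,s)=\sum_{v\in\frac12\bbZ^4}\big(1+|N_{s,\tau}g^{-1}v|^2\big)^{-A_0}.
\]
Let $L(\fz,s)\subset\bbC^2$ be the image of $\bbZ^4$ under the linear part of $N_{s,\tau}g^{-1}$. It is self-dual for the symplectic form. For such a lattice $L$ and $r\ge1$ we write
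\[
|(h,k)|_r=\max(r^{1/2}|h|,r^{-1/2}|k|),\qquad n(r)=\#\{v\in L:|v|_r\le1\},
\]
\[
\sigma(r)=\min_{0\ne(h,k)\in L}\max(r|h|,|k|)^2.
\]
The function $\sigma(r)$ is nondecreasing and $\sigma(r)/r^2$ is nonincreasing. By \eqref{wigner},
\begin{equation}\label{major}
|\vartheta|^2\ll\fm\ll n(1).
\end{equation}
This remains true when $b$ is replaced by any function with the same support and bounded derivatives.

The \emph{special point} attached to $(z,\alpha,\tau)$ is $\fz_*=(g_*,\tau)$, where $g_*$ is multiplication by $e(\Re(\alpha x))$ followed by the linear substitution identifying $\Lambda_z$ with $\bbZ^2$. We always assume that $1\ll y\ll\min(M,T/M)^2$ and $M\le T^{2/3}$. Let $\Sigma=[-\pi,\pi]^2\subset\bbC$. Convolving $W(\Re s)$ with $a^{-2}b(s/a)$ changes it by $O(a^2)$. Hence, with $ds$ denoting area,
\begin{equation}\label{integral}
S(z,\alpha,\tau;M)=a^{-1}\int_\Sigma W(\Re s)\,\vartheta(\fz_*,s)\,ds+O(1).
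\end{equation}

\subsection{Two families of deformations}

In \emph{Case I}, $\tau$ is fixed and $\cZ=\Gamma\backslash G$ with Haar measure.

In \emph{Case II}, $g$ lies in the unimodular subgroup $G'=GL_2(\bbR)\ltimes\bbR^4$ generated by linear substitutions, translations and linear phases, and $\tau$ varies. We let $\cZ=\cZ(C)$ be the set of $(g,\tau)$, with $g$ taken modulo $GL_2(\bbZ)\ltimes\bbZ^4$ on the left, such that $\big|\log|\det g|\big|+|\log(\tau/T)|\le C$. Here $C$ is a large constant and $\det$ refers to $GL_2$. The measure is $dg\,d\tau/T$.

In both cases $\cZ$ has bounded measure. Averaging over the translations in $g$ gives
\begin{equation}\label{mean}
\avg\fm(\fz,s)\ll1\quad\text{for each fixed $s$, $\tau$ and linear part of $g$.}
\end{equation}

Take coordinates centred at $s_0$ and put $X=(U-V)/2$, $Y=U+V-2$. Let $H_1,\dots,H_n$ be the nonzero real and imaginary parts of
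\begin{align*}
\text{I:}&\quad X;\quad X^2,\ |X|^2;\quad XY,\ \bar XY;\quad Y^2,\ |Y|^2;\\
\text{II:}&\quad X;\quad Y,\ 1-\Re(U\bar V);\quad \Re\big(X+\tfrac12(UV-1)\big)-\log|U|,\ \ \Im(2X-U\bar V).
\end{align*}
Let $e_i$ be the number of the group, between semicolons, in which $H_i$ occurs. Thus
\[
(n,p)=(12,32)\ \text{in Case I},\qquad(n,p)=(7,14)\ \text{in Case II},\qquad\text{where }p=\sum e_i.
\]
On the surface $x\xi=\tau$ write $U=1/V=e^w$, so that $X=\sinh w$ and $Y=2\cosh w-2$. One checks directly that on this surface
\begin{equation}\label{orders}
H_i=\phi_i(w)=P_i(w)+O(|w|^{e_i+1}),\qquad \nabla_VH_i\ll|w|^{\max(e_i-2,0)},
\end{equation}
with $P_i$ homogeneous of degree $e_i$. Let $\cV$ be the span of the $P_i$, and write $w=u+iv$. In Case I it is spanned by all forms of degrees $1,2,3$ together with $\Re w^4$, $\Im w^4$, $|w|^4$. In Case II it is spanned by all forms of degrees $1,2$ together with $u^3-3uv^2$ and $u^2v+v^3$.

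For $\ell>0$ and $\bc\in\bbR^n$ put
\[
H=\sum c_i\ell^{-e_i}H_i,\qquad \phi_\bc(s)=\sum c_i\ell^{-e_i}\phi_i(s-s_0).
\]
Write $H=H^0+c'\log|x/M|$ with $H^0$ a polynomial. Let $\Phi_\bc$ be the time-one map of the flow
\[
\dot g=2\pi i\,g\Op(H^0),\qquad\dot\tau=c'.
\]
It has the form $(g,\tau)\mapsto(g\,g_1(\tau),\tau+c')$, so it preserves the measure. Its inverse is $\Phi_{-\bc}$. In Case II we have $g_1\in G'$.

\begin{lemma}\label{deform}
Suppose that $\ell\ll1$, $d=\ell/a\ge\lambda^7$, $|\bc|\le\lambda^6$ and $|s-s_0|\ll\ell$. Put $\eta=\lambda^6/d$. Then:
\begin{itemize}
\item[(i)] $\vartheta(\Phi_\bc\fz,s)=e(\phi_\bc(s))\vartheta(\fz,s)+O(\eta\,\fm(\fz,s)^{1/2})$;
\item[(ii)] $\fm(\Phi_\bc\fz,s)=(1+O(\eta))\,\fm(\fz,s)$;
\item[(iii)] $L(\Phi_\bc\fz,s)$ is the image of $L(\fz,s)$ under a linear map which is $1+O(\eta)$ in each norm $|\cdot|_r$ with $1\le r\ll d$.
\end{itemize}
In Case II, $\Phi_\bc$ maps $\cZ(C)$ into $\cZ(C+1)$.
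\end{lemma}

\begin{proof}
In Case II, $\log\tau$ and $\log|\det g|$ change by $O(|\bc|\ell^{-3}/T)=O(\eta)$, which proves the last claim. Write
\[
H(x,\tau/x+\xi)=\phi_\bc(\log(x/M))+\Re(\mathsf v(x)\xi)+\mathsf q(\xi),
\]
where $\mathsf q$ is a quadratic form. Substitute $x=Me^s(1+ah)$ and $\xi=k/(aMe^s)$. A unit change of $k$ changes $V$ by $O(a^2)$. So by \eqref{orders}, in the variables $(h,k)$ and for bounded $h$,
\begin{equation}\label{sizes}
\partial_h^j\phi_\bc\ll|\bc|d^{-j},\qquad\partial_h^j\mathsf v\ll|\bc|d^{-2-j},\qquad\mathsf q\ll|\bc|d^{-4}|k|^2.
\end{equation}

Along the flow, each point $N_{s,\tau}g^{-1}v$ moves by the Hamiltonian vector field of the quadratic Taylor polynomial of $H$ at $N_{s,\tau}^{-1}(0)$. Here the term $c'\log|x/M|$ accounts for the dependence of $N_{s,\tau}$ on $\tau$. By \eqref{sizes}, the coefficients of $h$, $k$, $h^2$, $hk$, $k^2$ in this polynomial are $O(|\bc|)$ times $d^{-1},d^{-2},d^{-2},d^{-3},d^{-4}$ respectively. This gives (ii) and (iii).

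Since $H$ has degree at most $2$ in $\xi$, conjugation by $e(\tau\log|x|)$ turns $\Op(H)$ exactly into $\Op(H(x,\tau/x+\xi))$. By \eqref{sizes}, $(\Op(H)-\phi_\bc(s))\psi_{s,\tau}$ is $\eta$ times a function of the same shape as $\psi_{s,\tau}$, with another amplitude having bounded derivatives. Thus \eqref{major} gives $\dot\vartheta=2\pi i\phi_\bc(s)\vartheta+O(\eta\fm^{1/2})$, and (i) follows.
\end{proof}

\section{A decoupling inequality}\label{s3}

For a square $\theta\subset[0,1]^2$ let
\[
\mathcal U(\theta)=\{\xi\in\cV^*:|\xi(P)-c|\le2\sup\nolimits_\theta|P-c|\ \text{ for all }P\in\cV,\ c\in\bbR\}.
\]
These sets increase with $\theta$ and are compatible with translations and dilations of $w$. If $\theta$ has side $\delta$, then $\mathcal U(\theta)$ contains a neighbourhood of width $\gg\delta^4$ of the evaluation functionals at points of $\theta$.

\begin{proposition}\label{dec}
Divide $[0,1]^2$ into dyadic squares $\theta$ of side $\delta$, and let $f_\theta:\cV\to\bbC$ have Fourier support in $\mathcal U(\theta)$. In both cases,
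\[
\Big\|\sum_\theta f_\theta\Big\|_p\ll\delta^{-1-\ve}\Big(\avg_\theta\|f_\theta\|_p^p\Big)^{1/p}.
\]
\end{proposition}

We follow the induction of Bourgain, Demeter and Guth \cite{BDG}, in the form given by Guo and Zorin-Kranich \cite{GZ}, whose theorem does not cover our two spaces. Let $k$ be the largest degree in $\cV$. Let $\cV_l\subset\cV$ be the part of degree at most $l$, and put $n_l=\dim\cV_l$ and $t_l=pn_l/n$. We quote two results.

\smallskip
(D) For the space of all polynomials of degree at most $l$ in two variables without constant term, the inequality of Proposition \ref{dec} holds at the exponent $q_l$, where $(q_1,q_2,q_3)=(2,8,20)$. This is a case of \cite[Theorem 1.1]{GZ}. As usual the Fourier supports may be dilated by a constant. It applies to $\cV_l$ for $l<k$.

\smallskip
(K) Let $\Pi_1,\dots,\Pi_m$ be compact sets of linear surjections $\bbR^n\to\bbR^{n'}$, and let $\gamma=n/(n'm)\le1$. Suppose that $\dim W-\gamma\sum_j\dim\pi_jW\le\kappa$ for all subspaces $W$ and all $\pi_j\in\Pi_j$. Let $G_j$ be a nonnegative combination of indicator functions of preimages of unit balls under maps in $\Pi_j$, with coefficient sum $\|G_j\|$. Then on a ball $B$ of radius $R\ge1$,
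\[
\int_B\prod_jG_j^\gamma\ll R^{\kappa+\ve}\prod_j\|G_j\|^\gamma.
\]
This Kakeya--Brascamp--Lieb inequality is due to Maldague \cite{M} and Zorin-Kranich \cite{ZK}; see also \cite[\S4.1]{GOZZ}.

\smallskip
Let $\pi^l_wP$ be the collection of derivatives of $P$ at $w$ of orders $1,\dots,l$. This map has rank $n_l$ on $\cV$.

\begin{lemma}\label{rank}
For $l<k$ and any subspace $W\subset\cV$, we have $\dim\pi^l_wW\ge\frac{n_l}n\dim W$ for all $w$ outside an algebraic curve of bounded degree.
\end{lemma}

\begin{proof}
By considering minors, it is enough to prove this for the generic rank $r(W)$. The function $r(W)-\frac{n_l}n\dim W$ is submodular, so the sum of two minimizers is a minimizer. The largest minimizer is therefore invariant under translations and dilations, and in Case I also under rotations. So we may assume that $W\ne0$ has these invariances. It is then graded and, modulo constants, closed under differentiation. If $m_j$ is its dimension in degree $j$, then $r(W)=m_1+\dots+m_l$.

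In Case I the complexification of $W$ is spanned by a symmetric set of monomials $w^i\bar w^j$. Thus $m_1=2$, which settles $l=1$. For $l=2$ the claim is clear if $m_2=3$ or $m_3=0$. Otherwise $W$ consists of harmonic polynomials, and $r(W)=4\ge\frac5{12}\cdot8$. For $l=3$ we need $\dim W\ge4m_4$. If $m_4\ge1$ then $\dim W\ge8$, and if $m_4=3$ then $W=\cV$.

In Case II, if $m_3=0$, then either $m_1=2$, or $m_1=1$ and $m_2\le1$, and the claims hold. The cubics in $\cV$ include no nonzero cube of a linear form. So $m_3=1$ forces $m_1=2$ and $m_2\ge2$, which suffices. If $m_3=2$ then $W=\cV$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Normalize $\avg\|f_\theta\|_p^p=1$. Let $\mathsf D(\delta)$ be the supremum of $\delta\|\sum f_\theta\|_p$, and let $\beta$ be its exponent, that is, the upper limit of $\log\mathsf D(\delta)/\log(1/\delta)$. Suppose that $\beta>0$. For a dyadic square $J$ of side $\rho$ put $f_J=\sum_{\theta\subset J}f_\theta$. Rescaling gives
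\begin{equation}\label{rescale}
(\delta/\rho)\Big(\avg_J\|f_J\|_p^p\Big)^{1/p}\le\mathsf D(\delta/\rho).
\end{equation}

We first make the reduction of Bourgain and Guth \cite{BG}. Fix a large $L$ and then a much larger power of two $K$. On a ball of radius $K$, let $\mathcal S$ be the set of squares $\alpha$ of side $1/K$ for which $\sup|f_\alpha|$ is at least $K^{-2}$ times the largest such supremum. The other squares together contribute at most the largest supremum. If $|\mathcal S|\le LK$, we interpolate between local $L^2$ orthogonality and the trivial $L^\infty$ bound. This bounds the local $L^p$ norm by $O((LK)^{1-2/p})$ times the $\ell^p$ sum of the local $L^p$ norms of the $f_\alpha$. If $|\mathcal S|>LK$, we bound the sum by $K^4$ times a geometric mean over $\mathcal S$. Summing over the balls and using \eqref{rescale}, we get
\[
\mathsf D(\delta)\le CL\,\mathsf D(K\delta)+C_K\max_{|\mathcal S|>LK}\ \sup_f\ \delta\Big\|\prod_{\alpha\in\mathcal S}\|f_\alpha\|_{L^\infty(B(x,2K))}^{1/|\mathcal S|}\Big\|_{L^p_x}.
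\]
We choose $K$ with $K^\beta>CL$. Then the last supremum has exponent at least $\beta$ for some $\mathcal S$, which we fix. A curve of bounded degree meets $O(K)$ squares. By Lemma \ref{rank}, the sets $\Pi_\alpha=\{\pi_w^l:w\in\alpha\}$ satisfy the hypothesis of (K) with $\kappa\ll1/L$.

Let $\|f\|_{t,x,R}$ be the $L^t$ mean of $f$ against the weight $(1+|\cdot-x|/R)^{-100n}$. For $2\le t\le p$ put
\[
A_t(\rho,R)=\frac\delta\rho\,\Big\|\prod_{\alpha\in\mathcal S}\Big(\avg_{J\subset\alpha}\|f_J\|_{t,x,R}^t\Big)^{1/(t|\mathcal S|)}\Big\|_{L_x^p},
\]
where $J$ has side $\rho$. Scales are rounded to powers of $2$. By H\"older's inequality, $A_t$ increases with $t$ and $\log A_t$ is convex in $1/t$. For $l<k$ we claim that, up to factors $\delta^{-o(1)}$,
\begin{align}
A_{t_l}(\rho,\rho^{-l})&\le\rho^{-\kappa}A_{t_l}(\rho,\rho^{-l-1}),\label{inflate}\\
A_{q_l}(\rho,\rho^{-l-1})&\le A_{q_l}(\rho^{(l+1)/l},\rho^{-l-1}).\label{lower}
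\end{align}
For \eqref{inflate}, choose $w_J\in J$. The Fourier support of $f_J$ has width $O(\rho^{l+1})$ when tested against $\ker\pi^l_{w_J}$. Hence $\|f_J\|^t_{t,x,\rho^{-l}}$ is dominated by its weighted means on slabs of thickness $\rho^{-l}$ and length $\rho^{-l-1}$ parallel to this kernel. Now apply (K) on each ball of radius $\rho^{-l-1}$, noting that $p/t_l=n/n_l$. For \eqref{lower}, multiply $f_J$ by a cutoff with Fourier support in a ball of radius $\rho^{l+1}$, rescale $J$, and apply (D) on each coset of $\cV_l$.

Put $\rho=\delta^\nu$. If $\sup_fA_{t_l}(\rho,\rho^{-l})$ has exponent $\beta_l(\nu)$, let
\[
\mathsf x_l=\liminf_{\nu\to0}\,(\beta-\beta_l(\nu))/\nu.
\]
Define $\mathsf y_l$ in the same way from $A_{q_l}(\rho,\rho^{-l-1})$. All these numbers are at least $\beta$, because $A_t\le A_p\ll\mathsf D(\delta/\rho)$ by \eqref{rescale}. They are finite, because Bernstein's inequality bounds the geometric mean over $\mathcal S$ above by $\rho^{-O(1)}A_t$.

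Now combine \eqref{inflate} with convexity for $q_l\le t_l\le t_{l+1}$. Combine \eqref{lower} with convexity for $q_{l-1}\le q_l\le t_l$, or with $q_1\le t_1$ if $l=1$. The following inequalities hold up to $O(\kappa)$. In both cases $\mathsf y_1\ge2\mathsf x_1$. In Case II, where $(t_l)=(4,10,14)$,
\[
\mathsf x_1\ge\tfrac58\mathsf x_2+\tfrac38\mathsf y_1,\qquad
\mathsf y_2\ge\tfrac32\big(\tfrac{15}{16}\mathsf x_2+\tfrac1{16}\mathsf y_1\big),\qquad
\mathsf x_2\ge\tfrac7{15}\mathsf x_3+\tfrac8{15}\mathsf y_2.
\]
These give in turn $\mathsf y_1\ge5\mathsf x_2$, $\mathsf y_2\ge\frac{15}8\mathsf x_2$ and $\mathsf x_2\ge\frac7{15}\mathsf x_3+\mathsf x_2$. In Case I, where $(t_l)=(\frac{16}3,\frac{40}3,24,32)$,
\begin{gather*}
\mathsf x_1\ge\tfrac{25}{34}\mathsf x_2+\tfrac9{34}\mathsf y_1,\qquad
\mathsf y_2\ge\tfrac32\big(\tfrac{15}{17}\mathsf x_2+\tfrac2{17}\mathsf y_1\big),\qquad
\mathsf x_2\ge\tfrac35\mathsf x_3+\tfrac25\mathsf y_2,\\
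\mathsf y_3\ge\tfrac43\big(\tfrac9{10}\mathsf x_3+\tfrac1{10}\mathsf y_2\big),\qquad
\mathsf x_3\ge\tfrac49\mathsf x_4+\tfrac59\mathsf y_3.
\end{gather*}
These give $\mathsf y_1\ge\frac{25}8\mathsf x_2$, $\mathsf y_2\ge\frac{15}8\mathsf x_2$, $\mathsf x_2\ge\frac{12}5\mathsf x_3$, $\mathsf y_3\ge\frac95\mathsf x_3$ and $\mathsf x_3\ge\frac49\mathsf x_4+\mathsf x_3$.

In both cases $\beta\le\mathsf x_k\ll1/L$. Since $L$ was arbitrary, this is a contradiction.
\end{proof}

\section{Counting lattice points}\label{s4}

\subsection{Points near the surface $x\xi=\tau$}

\begin{lemma}\label{count}
Let $1\ll y\le T^{1/2}$ and $T^{2/7}\le M\le\lambda T^{1/2}$. At the special point attached to $(z,0,\tau)$ we have $\int_\Sigma\fm(\fz_*,s)\,ds\lesssim1$.
\end{lemma}

\begin{proof}
Put $\Delta=T^{1/3}$. The terms of $\fm$ with $|N_{s,\tau}g_*^{-1}v|>\lambda$ are negligible. Any other $v$ confines $s$ to a set of area $\lesssim\Delta^{-2}$. After doubling the lattice it therefore suffices to show, for $\tau\asymp T$, that
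\begin{equation}\label{N}
\#\{(x,\xi)\in\Lambda_z\times\Lambda_z^*:\ |x|\asymp M,\ |\xi-\tau/x|\lesssim\Delta/M\}\lesssim\Delta^2.
\end{equation}
Here $\Lambda_z^*=i\overline{\Lambda_z}$. Put $A=M/\sqrt y$, $N=M\sqrt y$ and $B=\tau/N$, so that $1\le A\lesssim B$ and $AB=\tau/y\ge\Delta$.

\emph{Suppose that $A\ge\Delta$.} Cut the annulus into cells of side $M/\Delta$. Two solutions in one cell differ by a lattice vector $(h,k)$ with
\[
|h|\ll M/\Delta,\qquad|k+\tau h/x^2|\lesssim\Delta/M.
\]
It suffices to count these vectors, summed over the cells. If $hk=0$, both entries are $\lesssim y^{-1/2}$, and there are $\lesssim1$ such vectors. Otherwise let $|h|\asymp\rho M/\Delta$ with $\rho\ll1$ dyadic, so that $|k|\lesssim\rho\Delta^2/M$. Since $\sqrt y\lesssim\min(M/\Delta,\Delta^2/M)$, there are $\lesssim\rho M^2/\Delta^2$ choices of $h$ and $\lesssim\rho\Delta^4/M^2$ choices of $k$. Each pair occurs in $\lesssim\rho^{-2}$ cells. This proves \eqref{N}.

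From now on $A<\Delta$. Write $\Im x=c\sqrt y$ and $\Re\xi=m\sqrt y$, with integers $c\ll A$ and $m\ll B$. For given $c$, the variable $u=\Re x/M$ runs over a progression of step $1/N$, and
\begin{equation}\label{row}
|m-Bf(u)|\lesssim\Delta/N,\qquad f(u)=\Re\,(u+ic/A)^{-1}.
\end{equation}
Each triple $(c,u,m)$ leaves $\lesssim\Delta/A$ choices of $\xi$. So we must show that there are $\lesssim A\Delta$ triples. If $\theta=\arg x$, then $|f^{(j)}|\asymp|\cos(j+1)\theta|$.

\emph{Suppose that $B\ge\Delta$.} Fix $c$. If $N\le\Delta$, then \eqref{row} trivially has $\lesssim\Delta$ solutions. Otherwise cut the range of $u$ into cells of length $1/\Delta$. With $R=B/N$, two solutions in one cell differ by $(j/N,k)$, where
\[
|j|\ll N/\Delta,\qquad|k-jRf'(u)|\lesssim\Delta/N.
\]
The pairs with $j=0$ contribute $\lesssim\Delta$ in total. Let $|j|\asymp J$. Near a zero of $f''$ we have $|f'|\asymp|f'''|\asymp1$. So we may restrict to an interval of length $O(\rho)$ on which $|f''|\asymp\rho$, where $\rho\ge1/\Delta$ is dyadic; for the smallest $\rho$ we only require $f''\ll\rho$. Each pair $(j,k)$ occurs in
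\[
\lesssim\Delta\min\big(\rho,\ \Delta/(JB\rho)\big)
\]
cells of this interval.

If $\rho\gg1$, there are $\lesssim J(1+JR)$ pairs, and they contribute $\lesssim\Delta$. If $\rho$ is small, then $k=0$ forces $J\lesssim1$, which is acceptable. For $k\ne0$ we fix either $j$ or $k$ and find $\lesssim J^2R\rho^2+J\min(1,R)$ pairs. They contribute
\[
\lesssim J^2R\rho^2\cdot\frac{\Delta^2}{JB\rho}+J\sqrt R\cdot\Delta\sqrt{\frac{\Delta}{JB}}\ll\Delta.
\]

\emph{Suppose that $B<\Delta$.} Multiplying \eqref{row} by $2c/(AB)$ gives $|\sin2\theta-2cmy/\tau|\lesssim\Delta^{-2}$. Put $\rho^2=|1-(2cmy/\tau)^2|+\Delta^{-2}$. Since $|f'|\asymp|\cos2\theta|$ and $f'$ has simple zeros, the pair $(c,m)$ confines $u$ to $O(1)$ intervals of length $\lesssim\Delta^{-2}/\rho$. These contain $\lesssim\Delta/(B\rho)$ admissible values. The divisor bound gives $\sum_{c,m}1/\rho\lesssim AB+\Delta\ll AB$. So again there are $\lesssim A\Delta$ triples.
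\end{proof}

\subsection{Excursions into the cusp}

A \emph{chain} is a sequence of powers of two $1=d_0<d_1<\dots<d_J\ll1/a$ such that each $r_j=\sqrt{d_jd_{j+1}}$ is a power of two with $r_j\ge\lambda d_j/2$. Then $J\ll1/\ve$, and there are $\lesssim1$ chains. A lattice \emph{follows} the chain if $\sigma(d_J)\ge d_J/(2\lambda^2)$ and if, for each $j<J$, we have $\sigma(r_j)\ge d_j/8$ and there is a vector with
\begin{equation}\label{follow}
\tfrac14\sqrt{d_j}\le r_j|h|\le2\sqrt{d_j},\qquad|k|\le2\sqrt{d_j}.
\end{equation}

\begin{lemma}\label{mass}
Let $\fz\in\cZ$, and let $\mathcal E$ be the set of $s\in\Sigma$ for which $L(\fz,s)$ follows a given chain. For every square $D$ of side $ad_J$ we have $\int_{D\cap\mathcal E}n(1)\,ds\lesssim a^2d_J$.
\end{lemma}

\begin{proof}
Up to the bounded map $(h,k)\mapsto(e^{-s}h,e^sk)$, the lattice $L(\fz,s)$ is
\[
L_w=\{(h,k+wh):(h,k)\in L_0\},\qquad w=a^2\tau e^{-2s},
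\]
with $L_0$ fixed. Since $|dw/ds|\asymp1/a$, we may work in the $w$-plane, and we use the defining conditions only up to constants. Both $n(r)$ and $\sigma(r)$ change by bounded factors when $w$ moves by $O(r)$.

We first show that if $r\ge d$ and $\sigma(r)\gg d$ at a point $w_0$ of a square of side $r$, then $n(d)$ has mean $O(\log T)$ on that square. Put $\mu=\sqrt{r/d}$ and use the norm $|\cdot|_r$ at $w_0$. The successive minima satisfy $\mu_1\gg1/\mu$, and $\mu_1\mu_4\asymp\mu_2\mu_3\asymp1$ by self-duality. So for $1/\mu\ll\rho\ll\mu$ there are $\ll\prod\max(1,\rho/\mu_i)\ll(\rho\mu)^2$ vectors of norm at most $\rho$. A vector counted by $n(d)$ somewhere in the square has norm $\rho\ll\sqrt r|h|+1/\mu\ll\mu$. It is counted on a disc of radius at most $\sqrt d/|h|$, hence on a proportion $O((\rho\mu)^{-2})$ of the square. Summing over dyadic $\rho$ proves the assertion.

Let $\mathcal E_j$ be the set where the conditions with index less than $j$ hold. We claim that for every square $Q$ of side $d_j$,
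\begin{equation}\label{ind}
\int_{Q\cap\mathcal E_j}n(1)\,dw\ll(\log T)^j\,d_j\,n(d_j),
\end{equation}
where $n(d_j)$ is evaluated at any point of $Q$. This is clear for $j=0$.

Let $Q$ have side $d_{j+1}$. A vector satisfying \eqref{follow} somewhere in $Q$ has bounded $|\cdot|_{d_{j+1}}$-norm on $Q$, and it confines $w$ to a disc of radius $O(r_j)$. So $Q\cap\mathcal E_{j+1}$ is covered by $O(n(d_{j+1}))$ squares of side $r_j$, each containing a point with $\sigma(r_j)\gg d_j$. Cut each of them into squares of side $d_j$. By \eqref{ind} and the previous paragraph, each contributes
\[
\ll(\log T)^{j+1}d_j(r_j/d_j)^2=(\log T)^{j+1}d_{j+1}.
\]
This proves \eqref{ind} by induction. Finally, $\sigma(d_J)\gg d_J/\lambda^2$ implies $n(d_J)\ll\lambda^4$.
\end{proof}

\section{A large value estimate}\label{s5}

\begin{definition}
Let $1\le d_*\ll1/a$. A \emph{cutoff of scale $d_*$} is a pair of measurable functions $0\le\omega\le\omega^*\le1$ of $(\fz,s)$, depending only on $\fm(\fz,s)$ and $L(\fz,s)$, such that
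\[
\omega(\Phi_\bc\fz,s)-\omega(\fz,s)\ll\eta\,\omega^*(\fz,s)
\]
in the situation of Lemma \ref{deform} whenever $d\gg d_*$. Its \emph{size} is
\[
\cB=\sup_D\Big\|\frac1{a^2d_*}\int_{D\cap\Sigma}\omega^*\fm^{1/2}\,ds\Big\|_{L^p(\cZ)},
\]
where $D$ runs over squares of side $ad_*$.
\end{definition}

Write $S_\omega$ for the main term of \eqref{integral} with the factor $\omega(\fz_*,s)$ inserted.

\begin{proposition}\label{large}
Fix $M$ and a cutoff. In Case I, $|S_\omega|^{32}\lesssim T^{10}\cB^{32}$ at every special point. In Case II,
\[
\sum_r|S_\omega(z_r,\alpha_r,\tau_r;M)|^{14}\lesssim T^5\cB^{14}
\]
for any special points with $|\tau_r-\tau_{r'}|\gg1$ for $r\ne r'$.
\end{proposition}

\begin{proof}
\emph{Step 1: a moment over the family.} For a function $|\beta(s)|\le1$ and a dyadic square $D\subset\Sigma$ of side $\ell$ put $I_D(\fz)=\int_D\beta\omega\vartheta\,ds$. We show that
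\begin{equation}\label{moment}
\|a^{-1}I_\Sigma\|_p\lesssim\cB.
\end{equation}
Let $\mathsf N(\ell)=\max_D\|I_D\|_p/(a\ell)$. By Minkowski's inequality, for $\ell\gg ad_*$,
\begin{equation}\label{trivial}
\Big\|\int_D\omega^*\fm^{1/2}\,ds\Big\|_p\ll\ell^2\cB/d_*.
\end{equation}
Thus $\mathsf N(\ell)\lesssim\cB$ when $ad_*\ll\ell\lesssim ad_*$. In particular we may assume that $ad_*\le\lambda^{-14}$.

Suppose that $\lambda^7ad_*\le\ell\le\lambda^{-5}$. Let $s_0$ be the lower left corner of $D$, and cut $D$ into $\lambda^2$ squares $D'$. For fixed $\fz$ put
\[
f_{D'}(\bc)=\int_{D'}\beta(s)\,\omega(\fz,s)\,\vartheta(\fz,s)\,e(\phi_\bc(s))\,ds.
\]
By \eqref{orders}, the frequency at $s=s_0+\ell w$ is $(P_i(w))_i+O(\ell)$. Multiply by $\varrho(\bc/\lambda^5)$, where $\varrho$ is a Schwartz function with compact Fourier support and $|\varrho|\ge1$ on the unit ball. The products satisfy the hypothesis of Proposition \ref{dec} with $\delta=1/\lambda$.

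For $|\bc|\le\lambda^6$, Lemma \ref{deform} and the definition of a cutoff give
\[
f_{D'}(\bc)=I_{D'}(\Phi_\bc\fz)+O\Big(\eta\int_{D'}\omega^*\fm^{1/2}\,ds\Big).
\]
By \eqref{trivial}, the sum of these errors has norm $O(\lambda^6a\ell\cB)$ in $L^p(\cZ)$. The range $|\bc|>\lambda^6$ contributes less, by the decay of $\varrho$. Raise the decoupling inequality to the power $p$ and integrate over $\fz$. Since $\Phi_\bc$ preserves the measure, we obtain
\[
\mathsf N(\ell)\ll\lambda^\ve\big(\mathsf N(\ell/\lambda)+\lambda^7\cB\big).
\]
In Case II the constant $C$ in $\cZ(C)$ is larger by $2$ on the right. We start from $\mathsf N(2\pi)\lesssim\mathsf N(\ell)$ with $\ell\asymp\lambda^{-5}$, and iterate until $\ell<\lambda^7ad_*$. There are at most $1/\ve$ steps, so $C$ stays bounded and \eqref{moment} follows.

Let $I^*(\fz)$ be the supremum of $a^{-1}|I_\Sigma(\fz)|$ over all $\beta$ with $\|\beta\|_{C^3}\le1$ on the torus $\Sigma$. Expanding $\beta$ in a Fourier series, we deduce that $\|I^*\|_p\lesssim\cB$.

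\emph{Step 2: a neighbourhood of a special point.} Take $s_0=0$, $\ell=1$ and a small constant $c>0$. Let $D_{s_1}$ be the unitary dilation by $e^{s_1}$. Consider the set $\mathcal O$ of points
\[
\fz=\Phi_\bc(\fz_*)D_{s_1},\qquad|\bc|\le c,\quad|s_1|\le c.
\]
Right multiplication by $D_{s_1}$ replaces $s$ by $s+s_1$ in $\fm$ and $L$, and also in $\vartheta$ up to a unimodular constant. Applying Lemma \ref{deform} to $\Phi_{-\bc}$, we find that
\begin{equation}\label{near}
S_\omega\ll I^*(\fz)+\lambda^6\int_\Sigma(\omega^*\fm^{1/2})(\fz,s)\,ds\qquad(\fz\in\mathcal O).
\end{equation}
By Step 1 and \eqref{trivial}, the right side has $L^p$ norm $\lesssim\cB$.

Use the symplectic coordinates $\sqrt\tau(U,V)$. In them, a quadratic form in $U,V$ with bounded coefficients generates a linear map at speed $T^{-1}$, and a linear form generates a translation at speed $T^{-1/2}$. The dilations are generated by $\Re(UV)$ and $\Im(UV)$. Modulo constants, these two functions and the $H_i$ form a basis of all directions in $\cZ$. Apart from the dilations there are four translations, together with eight linear directions in Case I, or two linear directions and $\tau$ in Case II. So, before passing to the quotient, $\mathcal O$ has measure
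\[
\asymp T^{-2}T^{-8}=T^{-10}\ \text{ in Case I},\qquad\asymp T^{-2}T^{-2}T^{-1}=T^{-5}\ \text{ in Case II}.
\]

It remains to check that $\mathcal O$ injects into the quotient. An identification between two of its points gives an affine automorphism of a translate of the lattice
\[
(\sqrt\tau/M)\Lambda_z\times(M/\sqrt\tau)\Lambda_z^*.
\]
Its linear part is $\operatorname{diag}(e^{s_2},e^{-s_2})+O(c/T)$ with $s_2\ll c$, and its translation part is $O(cT^{-1/2})$. The lattice has shortest vector of length $\mu\asymp\min(M,T/M)/\sqrt{Ty}\gg T^{-1/2}$. By self-duality it has a basis of vectors of length $O(1/\mu)$.

The linear part moves a shortest vector by $O(c\mu)$, and so fixes it. This forces $s_2\ll c/T$. The basis vectors then move by $O(c/(T\mu))<\mu$, so the linear part is the identity. The translation part is now a lattice vector shorter than $\mu$, hence zero.

In Case II the sets $\mathcal O$ of different special points are disjoint, because their $\tau$-coordinates are separated. Integrating the $p$th power of \eqref{near} over these sets proves the proposition.
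\end{proof}

\section{Proof of Theorem \ref{thm1}}

By \eqref{afe} and \eqref{high}, it suffices to treat $S=S(z,0,\tau;M)$ in the range of Lemma \ref{count}. Let $\chi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between. For $1\le\Omega\le T$ put
\[
\omega=\chi(\fm/\Omega^2),\qquad\omega^*=\mathbf 1_{\fm\le4\Omega^2}.
\]
By Lemma \ref{deform}(ii) this is a cutoff of scale $1$. Since $(1-\omega)\vartheta\ll\fm/\Omega$, Lemma \ref{count} gives
\begin{equation}\label{left}
S-S_\omega\lesssim T^{1/3}/\Omega+1.
\end{equation}
Taking $\Omega=1$ shows that $S\lesssim T^{1/3}$.

Consider Case I. By reduction theory, the symplectic lattices whose first two minima are $\asymp\mu_1\le\mu_2\ll1$ have measure $O(\mu_1^4\mu_2^2)$, and for them $n(1)\asymp(\mu_1\mu_2)^{-1}$. So the set where $n(1)\asymp2^j$ has measure $O((j+1)2^{-3j})$. By \eqref{major} and \eqref{mean},
\[
\cB^{32}\le\sup_s\int_\cZ\omega^*\fm^{16}\ll\sum_{j\ge0}(j+1)2^{-3j}\min(2^j,\Omega^2)^{15}\lesssim\Omega^{24}.
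\]
Proposition \ref{large} and \eqref{left}, with $\Omega=T^{1/84}$, give
\[
S\lesssim T^{5/16}\Omega^{3/4}+T^{1/3}/\Omega\ll T^{9/28}.
\]

In Case II, \eqref{mean} gives $\cB^{14}\ll\Omega^{12}$. Suppose that $|S|\ge Z\ge T^{2/7}$ at $K\ge1$ special points with separated $\tau_r$. Choose $\Omega=\lambda^CT^{1/3}/Z$, with $C$ so large that $\Omega\ge1$ and \eqref{left} forces $|S_\omega|\ge Z/2$. Proposition \ref{large} then gives
\[
K\lesssim T^5\Omega^{12}Z^{-14}\lesssim T^9Z^{-26}.
\]
Sum over dyadic $Z$ and $M$. The values $\lesssim T^{2/7}$ contribute $\lesssim T^{1+52/7}\le T^9$. Hence $\sum_r\cF(t_r)^{26}\lesssim T^9$ for all $1$-separated $t_r\in[T,2T]$, which implies the moment bound. Chebyshev's inequality gives $\cF(T)\ll T^{4/13+\ve}$ for almost all $T$.

Finally, if $z$ is not an integer translate of a point of $\cD$, then $y<1$ and the representative of $z$ in $\cD$ has imaginary part at most $1/y$. As in \cite{HX}, it follows that
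\begin{equation}\label{all}
F(z,1/2+iT)\ll y^{-1/2}+\cF(T)\qquad(z\in\bbH).
\end{equation}
This proves the assertions about \eqref{shape}.

\section{Proof of Theorem \ref{thm2}}

For bounded $y$ the loss from truncation can be avoided. We stop the decoupling at a scale adapted to each excursion into the cusp.

\begin{lemma}\label{partition}
Let $T^{1/3}\le M\le T^{2/3}$. There are $\lesssim1$ cutoffs, each of size $\cB\lesssim1$, such that $\sum\omega(\fz_*,s)=1$ on $\Sigma$ for every special point with $y\asymp1$.
\end{lemma}

\begin{proof}
Put
\[
\mathsf t_d=1-\chi(\lambda^2\sigma(d)/d),\qquad\chi_{d,r}=\chi(\sigma(r)/d)-\chi(\sigma(2r)/d)\ge0.
\]
To a chain we attach
\[
\omega=\mathsf t_{d_J}\prod_{j<J}(1-\mathsf t_{d_j})\chi_{d_j,r_j},
\]
and we let $\omega^*$ be the indicator function of the lattices that follow the chain.

If $\chi_{d,r}\ne0$, then $d/4<\sigma(r)<2d$ and $\sigma(2r)>\max(d,\sigma(r))$. A vector attaining $\sigma(r)$ therefore has $\sqrt d/2<r|h|<\sqrt{2d}$ and $|k|<\sqrt{2d}$. If $\mathsf t_d\ne0$, then $\sigma(d)>d/\lambda^2$. So $\omega^*=1$ on the support of $\omega$, and this survives the perturbations in Lemma \ref{deform}(iii). These perturbations change each factor of $\omega$ by $O(\eta)$. Thus $(\omega,\omega^*)$ is a cutoff of scale $d_J$. Since $\fm^{1/2}\ll n(1)$, Lemma \ref{mass} gives $\cB\lesssim1$.

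Now take a special point with $y\asymp1$, and put $d_\infty=a^2\min(M,T/M)^2\in[1,1/a]$. We claim that $\sigma(d_\infty)\gg d_\infty$. A vector with $|v|_{d_\infty}\le c$ comes from $(h_0,k_0)\in\Lambda_z\times\Lambda_z^*$ with
\[
|h_0|\ll c\max(1,M^2/T),\qquad|k_0+\tau h_0(Me^s)^{-2}|\ll c\min(1,T/M^2).
\]
Let $c$ be small. If $M^2\le T$, we get $h_0=0$ and then $k_0=0$. If $M^2>T$, we get $k_0=0$ and then $h_0=0$. This proves the claim, and hence
\begin{equation}\label{sigma}
\sigma(r)\gg\min(r^2/d_\infty,\,d_\infty).
\end{equation}

Let $C$ be a large constant. Suppose that $d\le Cd_\infty$ is a power of two with $\mathsf t_d\ne1$. Then $\sigma(d)<2d/\lambda^2$, so $\sigma(\lambda d/2)<d$, and \eqref{sigma} gives $d\ll d_\infty/\lambda^2$. In particular $\sigma(d_\infty)\ge2d$. The sum of $\chi_{d,r}$ over powers of two $r\ge\lambda d/2$ therefore telescopes to $1$. By \eqref{sigma}, its nonzero terms have $r^2/d\le Cd_\infty$. Starting from $d=1$ and iterating the identity
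\[
1=\mathsf t_d+(1-\mathsf t_d)\sum_{r\ge\lambda d/2}\chi_{d,r},
\]
with $d$ replaced by $r^2/d$ at each step, we obtain $\sum\omega=1$.
\end{proof}

Lemmas \ref{short} and \ref{partition} and Proposition \ref{large} show that
\begin{equation}\label{round}
\sum_r|S(z_r,\alpha_r,\tau_r;M)|^{14}\lesssim T^5,\qquad S(z,\alpha,\tau;M)\lesssim T^{5/16},
\end{equation}
whenever the imaginary parts are $\asymp1$, the $\tau_r$ are separated, and $T^{2/7}\le M\le T^{2/3}$.

Let $z\in\cD$ and $t\in[T,2T]$. If $y\ge T^{1/10}$, Theorem \ref{thm1} gives $y^{-1/2}E(z,1/2+it)\ll T^{2/7}$. Otherwise choose a power of four $m\asymp y$. The lattice $m^{1/2}\Lambda_z$ has index $m$ in $\Lambda_{z/m}$. Detecting it by additive characters, we get
\[
|S(z,0,\tau;M)|\le m^{1/2}\max_\alpha|S(z/m,\alpha,\tau;Mm^{1/2})|.
\]
Here $\Im(z/m)\asymp1$, and $Mm^{1/2}\le T^{2/3}$ for the values of $M$ in \eqref{afe}. There are $O(\log T)$ possibilities for $Mm^{1/2}$. So \eqref{afe} and \eqref{round} give
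\[
\sum_r\cM(t_r)^{14}\lesssim T\cdot(T^{2/7})^{14}+T^5\ll T^5
\]
for all $1$-separated $t_r\in[T,2T]$, and also $\cM(t)\lesssim T^{5/16}$. This proves the moment bound and Remark \ref{rem1}. The bound for almost all $T$ follows from Chebyshev's inequality.

\section{Proof of Theorem \ref{thm3}}

We use the reduction to level one from \cite[\S6]{HX}. Let $\fa\sim1/v$ with $q=vw$, and let $F_\fa$ be $E_\fa$ minus its constant term. Then
\[
F_\fa(z,s)=\prod_{p\mid q}(1-p^{-2s})^{-1}\,\mu(v)(qv)^{-s}\sum_{\beta\mid v}\sum_{\gamma\mid w}\mu(\beta\gamma)\beta^s\gamma^{-s}F(\beta\gamma z,s).
\]
Inserting \eqref{all}, we obtain
\[
F_\fa(z,1/2+iT)\ll q^\ve\big((qvy)^{-1/2}+q^{-1/2}\cF(T)\big).
\]
Theorem \ref{thm1} now gives both exponents, with an exceptional set that depends only on $\cF$. If $\fa\sim\infty$, then $v=q$, and $(qvy)^{-1/2}\ll q^{-1/2}$ for $y\gg1/q$. This gives the last assertion.

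\end{document}
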